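# Exponential convergence of hp-FEM on polytopes of any dimension, with the optimal rate for fractional and singularly perturbed diffusion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a second-order elliptic operator with piecewise analytic coefficients and mixed boundary conditions, or the integral fractional Laplacian, on a possibly curved Lipschitz polytope in $\mathbb R^d$. We give one explicit sequence of $hp$ spaces whose Galerkin approximations of $F(L)f$ converge like $\exp(-bN^{1/(2d)})$ in the dimension $N$. This holds for every piecewise analytic $f$, uniformly over bounded holomorphic functions $F$ on a sector. It covers singularly perturbed, fractional, and space-time fractional problems without compatibility conditions. We prove that the exponent $1/(2d)$ is optimal among all convex meshes and all degree distributions. For second-order problems without a small parameter we obtain $\exp(-bN^{1/(2d-1)})$, which is the Babuška–Guo rate on general curved polyhedra.

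## 1. Introduction

Melenk and Rieder [1] proved exponential convergence of an $hp$ method for $\partial_t^\gamma u+L^\beta u=g$ with incompatible analytic data. Their concrete spaces require $d\le2$ and an analytic boundary. The obstacle to going further is the approximation of $(L-z)^{-1}f$ uniformly in $z$, because boundary layers interact with edge and vertex singularities.

To my knowledge, the best previous results are as follows.

* **Singular perturbations and spectral fractional powers.** The rate is $\exp(-bN^{1/(d+1)})$ for analytic boundaries and $d\le2$ [1]. On curved polygons, Banjai, Melenk and Schwab [3, 4] obtain spaces with rate $\exp(-bN^{1/4})$, using Melenk's two-dimensional regularity theory [2]. No analogue was known for general polyhedra.
* **The integral fractional Laplacian.** Faustmann, Marcati, Melenk and Schwab proved exponential convergence on polygons [5] and weighted analytic regularity on polyhedra [6]. With Bahr, they obtained $\exp(-bN^{1/6})$ for the stationary problem on the cube in 2026, leaving general polyhedra to future work [7].
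* **Second-order problems without a parameter.** The three-dimensional rate $\exp(-bN^{1/5})$ was put forward by Babuška and Guo [8]. Costabel, Dauge and Nicaise [9] proved the required regularity for constant coefficients on straight polyhedra. Schötzau, Schwab and Wihler proved the rate on axiparallel polyhedra [10, 11].
* **Lower bounds** for free meshes and degrees are known in one dimension [12, 13].

This paper treats all three problems on general curved polytopes in every dimension (Theorems 1 and 4). It also proves a multidimensional lower bound matching Theorem 1 (Theorem 3).

The proof uses no asymptotic expansions and no case distinctions between vertices, edges and faces. Rescaling the barycentric coordinates of a triangulation gives bi-Lipschitz maps that preserve every simplex. Solutions depend holomorphically on the scaling factors, uniformly in $z$, and this is exactly the anisotropic regularity that geometric meshes need. Holomorphic dependence on a deformation is a classical device, used in complex dilation [14], Angenent's parameter trick [15], and shape holomorphy [16]. The passage from resolvents to $F(L)$ by contour integrals follows [17, 1].

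## 2. Setting and results

### Geometry and data

Let $\Omega\subset\mathbb R^d$ be a bounded Lipschitz domain with an *analytic triangulation*. This consists of a finite simplicial complex $\Sigma$ with vertex set $\mathcal N$ and a homeomorphism $\Psi:\Sigma\to\overline\Omega$. On each closed $d$-simplex $K$, the restriction $\Psi_K$ must extend analytically to a neighbourhood of $K$, with invertible differential. Every Lipschitz polytope has such a triangulation, with affine $\Psi_K$.

We describe points of $\Sigma$ by their barycentric coordinates $\lambda=(\lambda_v)_{v\in\mathcal N}$ and identify $\lambda$ with $x=\Psi(\lambda)$. The $\lambda_v$ are then the hat functions. We write $v\in K$ for the vertices of $K$.

Fix a complex neighbourhood of each $K$. A function $f$ is *piecewise analytic* if each $f\circ\Psi_K$ extends from the interior of $K$ to a bounded holomorphic function on that neighbourhood. Let $[f]$ be the largest of the supremum norms. Jumps between simplices are allowed, and no boundary condition is imposed.

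### Operators

Let $m$ be piecewise analytic with $\inf m>0$. Give $L^2(\Omega)$ the inner product $\int_\Omega m u\bar v$ and norm $\|\cdot\|$. Let $L$ be the self-adjoint operator associated with one of the following forms on a space $V$.

**(E)** $D$ is a possibly empty union of closed boundary facets, $V=H^1_D=\{v\in H^1(\Omega):v|_D=0\}$, and
$$a(u,v)=\int_\Omega A\nabla u\cdot\nabla\bar v+\sigma u\bar v .$$
Here $A$ and $\sigma\ge0$ are real and piecewise analytic, $A$ is symmetric and uniformly positive definite, and $a$ is assumed coercive.

**(I)** $0<s<1$, $D=\partial\Omega$, $V=\widetilde H^s(\Omega)=\{v\in H^s(\mathbb R^d):\operatorname{supp}v\subset\overline\Omega\}$, and
$$a(u,v)=c_{d,s}\iint_{\mathbb R^d\times\mathbb R^d}\frac{(u(x)-u(y))\overline{(v(x)-v(y))}}{|x-y|^{d+2s}}\,dx\,dy .$$

Put $\|v\|_\theta=\|L^{\theta/2}v\|$ for $0\le\theta\le1$, so that $\|\cdot\|_1$ is the energy norm. Let $\xi_1>0$ be the smallest eigenvalue of $L$. Fix $0<\omega<\xi_1$ and $0<\vartheta\le\pi/4$, and set
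$$Z=\{z\ne\omega:|\arg(z-\omega)|<\vartheta\}.$$

### Spaces

The mesh $\mathcal M_n$ is obtained by cutting every $K$ along the hyperplanes
$$\lambda_v=2^{-k},\qquad v\in K,\quad 1\le k\le n .$$
At each point some coordinate is at least $1/(d+1)$, so there are $O(n^d)$ cells.

Let $V_p$ consist of the continuous functions that vanish on $D$ and are polynomials in $\lambda$ of total degree at most $p$ on each cell of $\mathcal M_p$. Let $X$ be any finite-dimensional space with $V_p\subset X\subset V$.

For example, triangulate the cells conformingly with boundedly many simplices each, and take the usual Lagrange elements of degree $p$. No angle condition is needed. For this choice,
$$N=\dim X\le Cp^{2d}.$$
Let $L_X$ be the operator on $X$ induced by $a$, and let $P$ be the $L^2$ projection onto $X$.

### Results

For a Hilbert space $H$ and holomorphic $F:Z\to H$, put
$$|F|_\theta=\sup_{z\in Z}|z|^{\theta/2}\|F(z)\|_H.$$
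The eigenfunction expansion defines $F(L)f\in H\otimes L^2$. The case $H=\mathbb C$ suffices except for the space-time estimate below.

**Theorem 1.** There are $C,b>0$, depending only on the triangulation, $L$, $Z$ and the fixed complex neighbourhoods, such that
$$\|F(L)f-F(L_X)Pf\|_\theta\le Ce^{-bp}\,|F|_\theta\,[f]$$
for all $p\ge1$, all $X$ as above, all $\theta\in[0,1]$, all $F$ with $|F|_\theta<\infty$, and all piecewise analytic $f$.

The same bound holds with $F(L_X)$ replaced by $\sum_jw_jF(z_j)(z_j-L_X)^{-1}$, for $O(p^2)$ explicit nodes and weights independent of $F$ and $f$.

**Corollary 2.** Let $0<\beta,\gamma\le1$ and $[f]\le1$. The constants below may also depend on $\beta,\gamma$.

(a) For every $\epsilon>0$, the solution of $\epsilon^2Lu+u=f$ and its Galerkin approximation $u_X$ satisfy
$$\epsilon\|u-u_X\|_1+\|u-u_X\|\le Ce^{-bp}.$$

(b) $\|L^{-\beta}f-L_X^{-\beta}Pf\|_\beta\le Ce^{-bp}$.

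(c) Let $\partial_t^\gamma u+L^\beta u=g$ and $u(0)=f$, with the Caputo derivative. Assume $g$ is measurable in time and $[g(t)]\le M$. Let $\partial_t^\gamma u_X+L_X^\beta u_X=Pg$ and $u_X(0)=Pf$. Then $e=u-u_X$ satisfies, for all $t,T>0$,
$$\|e(t)\|\le C(1+Mt^\gamma)e^{-bp},\qquad \|e(t)\|_\beta\le C(t^{-\gamma/2}+Mt^{\gamma/2})e^{-bp},$$
$$\int_0^Tt^{\gamma-1}\|e(t)\|_\beta^2\,dt\le C(1+M^2T^{2\gamma})e^{-2bp}.$$

Part (a) has no scale-resolution condition. Part (c) does not need the specially prepared discrete initial value used in [1].

**Theorem 3 (optimality).** Let $\Omega=(0,1)^d$, let $L=1-\Delta$ with Neumann conditions, and let $f=\sum_ix_i(1-x_i)$. Put $u=L^{-\beta}f$ with $0<\beta<1$. There are $c,\varepsilon_0>0$, depending only on $d$ and $\beta$, with the following property.

Partition $\Omega$ into finitely many convex sets $T$, and let $v|_T$ be a polynomial of total degree at most $p_T$. If $\|u-v\|\le\varepsilon\le\varepsilon_0$, then
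$$\sum_T\dim\mathbb P_{p_T}\ge c\,\bigl(\log(1/\varepsilon)\bigr)^{2d}.$$

The cells may be arbitrarily anisotropic, and $v$ may be discontinuous. Our spaces attain this count. The statement is one of worst-case optimality: on special domains, such as the smooth ones in [1], better exponents are possible.

**Theorem 4.** Let $d\ge2$ and let $L$ be of type (E). There are conforming simplicial meshes $\mathcal T_n$ with $O(n^{d-1})$ elements, defined in Section 8, and constants $C,b,c_0>0$ with the following property. For piecewise analytic $f$, the Galerkin solution of $Lu=f$ with Lagrange elements of degree $p\ge c_0n$ has $H^1$ error at most $Ce^{-bn}[f]$.

For $p=\lceil c_0n\rceil$, this is the rate $\exp(-b'N^{1/(2d-1)})$.

### Results used from the literature

Apart from textbook facts, we use two small regularity shifts. There is $\kappa\in(0,1/2)$, with $s+\kappa<1$ in case (I), such that for $u\in\operatorname{dom}L$,
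$$\|u\|_{H^{1+\kappa}(\Omega)}\le C\|Lu\|\ \text{ in case (E)},\qquad \|u\|_{\widetilde H^{s+\kappa}(\Omega)}\le C\|Lu\|\ \text{ in case (I)}.\tag{1}$$

The first is a special case of the main theorem of [18]. That theorem gives the shift for mixed boundary conditions when the entries of $A$ are multipliers on some $H^t(\Omega)$ with $t>0$. Our piecewise smooth coefficients are multipliers for all $0<t<1/2$. The second follows from [19, Theorem 1.1], which holds on every bounded Lipschitz domain.

Throughout, constants are independent of $p,n,X,f,F,\theta$ and of the parameters $z,\delta$ below.

## 3. Uniform analytic regularity

Let $\mathbb D_r=\{\zeta\in\mathbb C^{\mathcal N}:\max_v|\zeta_v|<r\}$. Define
$$\phi_\zeta(\lambda)_v=\frac{(1+\zeta_v)\lambda_v}{1+\sum_w\zeta_w\lambda_w},\qquad \Phi_\zeta(x)=\Psi_K\bigl(\phi_\zeta(\lambda(x))\bigr)\quad\text{on }K .$$

**Lemma 5.** There is $r_0>0$ such that the following hold on $\mathbb D_{r_0}$.

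1. The map $\zeta\mapsto\Phi_\zeta\in W^{1,\infty}(\Omega;\mathbb C^d)$ is bounded and holomorphic, $\Phi_0=\mathrm{id}$, and $\operatorname{Lip}(\Phi_\zeta-\mathrm{id})\le1/4$.
2. For real $\zeta$, $\Phi_\zeta$ is a bi-Lipschitz bijection of $\overline\Omega$ that maps every simplex of every dimension onto itself.
3. For piecewise analytic $f$, the map $\zeta\mapsto f\circ\Phi_\zeta$ extends from real $\zeta$ to a holomorphic $L^\infty$-valued map $f_\zeta$, bounded by $[f]$.

*Proof.* On each closed $K$, the formulas are jointly analytic in $(\zeta,x)$ for small $\zeta$, and $\phi_\zeta(\lambda)=\lambda+O(|\zeta|)$. This gives 3.

The pieces of $\Phi_\zeta$ agree on common faces for real $\zeta$, hence for complex $\zeta$ by the identity theorem. This gives 1, since the $W^{1,\infty}$ norm controls the Lipschitz constant on a Lipschitz domain.

For real $\zeta$, the map $\phi_\zeta$ preserves positivity and the support of $\lambda$. Its inverse is $\phi_{\zeta'}$ with $1+\zeta_v'=(1+\zeta_v)^{-1}$. Together with 1, this gives 2. ∎

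For $r\le r_0$, let $\mathcal A_r$ be the set of $u\in L^2$ for which $\zeta\mapsto u\circ\Phi_\zeta$ extends from real $\zeta$ to a bounded holomorphic map $\mathbb D_r\ni\zeta\mapsto u_\zeta\in L^2$. Put $\|u\|_{\mathcal A_r}=\sup_\zeta\|u_\zeta\|$.

Fix $\omega'\in(\omega,\xi_1)$, and let $Z'$ be the open sector with vertex $\omega'$ and half-angle $\vartheta/2$. Then
$$|\xi-z|\ge c(\xi+|z|)\qquad(\xi\ge\xi_1,\ z\notin Z').\tag{2}$$

**Proposition 6.** There is $r>0$ such that, for all $z\notin Z'$ and piecewise analytic $f$, the function $u=(L-z)^{-1}f$ satisfies
$$\|Lu\|+(1+|z|)\|u\|_{\mathcal A_r}\le C[f].$$

*Proof.* The bound on $Lu$ follows from (2). Give $V$ the norm $\|v\|_{(z)}^2=a(v,v)+|z|\|v\|^2$. By (2) and the spectral theorem, $L-z$ is an isomorphism from this space onto its antidual, with inverse bounded independently of $z$.

Let $J_\zeta=\det D\Phi_\zeta$. For real $\zeta$, composition with $\Phi_\zeta$ is a bijection of $V$. A change of variables shows that $u_\zeta=u\circ\Phi_\zeta$ solves
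$$a_\zeta(u_\zeta,v)-z\int_\Omega J_\zeta m_\zeta u_\zeta\bar v=\int_\Omega J_\zeta m_\zeta f_\zeta\bar v\qquad(v\in V),\tag{3}$$
with $a_\zeta$ as follows.

In case (E), $a_\zeta$ has coefficients $J_\zeta(D\Phi_\zeta)^{-1}A_\zeta(D\Phi_\zeta)^{-T}$ and $J_\zeta\sigma_\zeta$.

In case (I), first extend $\Phi_\zeta-\mathrm{id}$ by a bounded linear extension operator $W^{1,\infty}(\Omega)\to W^{1,\infty}(\mathbb R^d)$ that preserves real functions. For small real $\zeta$, this gives a bi-Lipschitz bijection of $\mathbb R^d$ preserving $\overline\Omega$. The kernel of $a_\zeta$ is the original kernel multiplied by
$$J_\zeta(x)J_\zeta(y)\left(\frac{\sum_i(\Phi_\zeta(x)-\Phi_\zeta(y))_i^2}{|x-y|^2}\right)^{-(d+2s)/2}.$$
For complex $\zeta$, the quotient in parentheses is $1+O(|\zeta|)$ uniformly in $x\ne y$. Thus the multiplier is holomorphic with values in $L^\infty(\mathbb R^{2d})$.

In both cases, the form on the left of (3) extends holomorphically in $\zeta$. On a pair $(w,v)$, it differs from its value at $\zeta=0$ by at most
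$$C|\zeta|\bigl(\|w\|_1\|v\|_1+|z|\|w\|\|v\|\bigr)\le C|\zeta|\,\|w\|_{(z)}\|v\|_{(z)} .$$
A Neumann series therefore solves (3) uniquely and holomorphically on a polydisc $\mathbb D_r$ independent of $z$. For real $\zeta$, uniqueness identifies this solution with $u\circ\Phi_\zeta$.

Finally, $\|v\|\le C(1+|z|)^{-1/2}\|v\|_{(z)}$. Applying this to the right side of (3) and then to the solution gives $\|u_\zeta\|\le C(1+|z|)^{-1}[f]$. ∎

To see what this means, let $W$ be the extension of $u|_K$ that is homogeneous of degree zero in $(\lambda_v)_{v\in K}$. Then $u_\zeta=W(((1+\zeta_v)\lambda_v)_v)$, so Cauchy's estimates give the anisotropic weighted bounds
$$\|\lambda^\alpha\partial^\alpha W\|_{L^2(K)}\le C\,\alpha!\,r^{-|\alpha|}(1+|z|)^{-1}[f].$$

## 4. Smoothing that preserves this regularity

Let $0<\delta\le1/(2d+2)$. Put $g_\delta(w)=(\pi\delta^2)^{-d/2}\exp(-\sum_iw_i^2/\delta^2)$ and
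$$I_u(x)=\int_\Omega g_\delta(x-y)u(y)\,dy,\qquad Gu=I_u/I_1 .$$
The functions $I_u$ are entire. The cone condition gives $I_1\ge c>0$ on $\overline\Omega$.

For $\lambda\in K$ and $t\ge0$, define
$$B_K(\lambda;r,t)=\Bigl\{\lambda+h:\ h=(h_v)_{v\in K}\in\mathbb C^{d+1},\ \sum_vh_v=0,\ |h_v|<r(\lambda_v+t)\Bigr\}.$$

**Lemma 7.** For each $r\in(0,r_0]$ there are $r',C>0$ such that, for $u\in\mathcal A_r$, the function $(Gu)\circ\Psi_K$ is holomorphic on every $B_K(\lambda;r',\delta)$ and bounded there by $C\delta^{-d/2}\|u\|_{\mathcal A_r}$.

*Proof.* For fixed $Y\in\mathbb C^d$,
$$I_u(Y)=\int_\Omega g_\delta(Y-\Phi_\zeta(y))\,u_\zeta(y)J_\zeta(y)\,dy .\tag{4}$$
For real $\zeta$ this is a change of variables. The identity theorem extends it to $\mathbb D_r$.

Take $Y=\Phi_\zeta(x)+\delta\eta$, where $x\in\overline\Omega$, $\eta\in\mathbb C^d$ and $|\eta|<1$. Then $Y-\Phi_\zeta(y)=w+e$, where $w=x-y$ is real and $|e|\le|w|/4+\delta$. Hence
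$$\operatorname{Re}\sum_i(w_i+e_i)^2\ge\tfrac12|w|^2-3|e|^2\ge\tfrac18|w|^2-6\delta^2 .$$
The kernel in (4) is thus bounded by $C\delta^{-d}e^{-|x-y|^2/(8\delta^2)}$. Consequently,
$$|I_u(Y)|\le C\delta^{-d/2}\|u\|_{\mathcal A_r},\qquad |I_1(Y)|\le C .$$
The function $(\zeta,\eta)\mapsto I_1(Y)$ is holomorphic, bounded, and at least $c$ at the origin. By Cauchy's estimates, $|I_1(Y)|\ge c/2$ when $|\zeta|,|\eta|\le r_1$, with $r_1>0$ independent of $x$ and $\delta$. At these points $Gu$ is holomorphic and obeys the claimed bound.

Now let $\lambda+h\in B_K(\lambda;r',\delta)$. Put $\zeta_v=h_v/(\lambda_v+\delta)$ for $v\in K$, and $\zeta_v=0$ otherwise. Since $\zeta_v\lambda_v=h_v-\delta\zeta_v$ and $\sum h_v=0$,
$$\phi_\zeta(\lambda)=\frac{\lambda+h-\delta\zeta}{1-\delta\sum_v\zeta_v}=\lambda+h+O(r'\delta).$$
Therefore $\Psi_K(\lambda+h)=\Phi_\zeta(\Psi(\lambda))+\delta\eta$ with $|\zeta|,|\eta|\le Cr'$. Choose $r'$ small enough. ∎

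To impose the boundary condition, we use the cutoff
$$\chi=\prod_{S}\Bigl(1-\prod_{v\in\mathcal N,\ v\notin S}(1-\lambda_v/\delta)_+\Bigr),$$
where $S$ runs over the facets in $D$. It vanishes on $D$ and satisfies $0\le\chi\le1$ and $|\nabla\chi|\le C/\delta$.

If $\chi\ne1$ at a point, then for some $S$ all coordinates $\lambda_v$ with $v\notin S$ are below $\delta$. Such a point lies within $C\delta$ of $D$. If $\delta=2^{-k}$, then $\chi$ is a polynomial on each cell of $\mathcal M_k$, of degree at most a fixed integer $C_\chi$.

**Lemma 8.** For $u\in\operatorname{dom}L$,
$$\|u-\chi Gu\|_1\le C\delta^\kappa\|Lu\|.$$
In case (E), also $\|u-\chi Gu\|\le C\delta^{1+\kappa}\|Lu\|$.

*Proof.* Write $\langle v\rangle=\|v\|+\delta\|\nabla v\|$. We show that
$$\langle u-\chi Gu\rangle\le C_t\,\delta^{1+t}\|u\|_{H^{1+t}}\qquad(u\in H^1_D\cap H^{1+t},\ 0\le t<\tfrac12).\tag{5}$$
Multiplication by $\chi$ and by $1/I_1$ is uniformly bounded in the norm $\langle\cdot\rangle$.

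Normalize $\|u\|_{H^{1+t}}=1$, and let $U\in H^{1+t}(\mathbb R^d)$ be an extension with norm at most $C$. Let $\mathcal S_\varrho=\{x\in\mathbb R^d:\operatorname{dist}(x,\partial\Omega)\le\varrho\}$. The fractional Hardy inequality [20, §1.4.4], applied on both sides of $\partial\Omega$, gives
$$\|\nabla U\|_{L^2(\mathcal S_\varrho)}\le C\varrho^t\qquad(\varrho>0).\tag{6}$$

On $\Omega$ we have
$$I_1\,(Gu-u)=(g_\delta*U-U)-R,\qquad R(x)=\int_{\mathbb R^d\setminus\Omega}g_\delta(x-y)(U(y)-U(x))\,dy .$$
The Fourier transform gives $\langle g_\delta*U-U\rangle\le C\delta^{1+t}$.

If $x\in\Omega$ and $x+h\notin\Omega$, the segment between these points lies in $\mathcal S_{|h|}$. For fixed $h$, estimate (6) therefore bounds the $L^2$ norms of $U(x+h)-U(x)$ and $\nabla U(x)$ over such $x$ by $C|h|^{1+t}$ and $C|h|^t$. Minkowski's inequality yields
$$\langle R\rangle\le C\int_{\mathbb R^d}\Bigl[\bigl(g_\delta(h)+\delta|\nabla g_\delta(h)|\bigr)|h|+\delta g_\delta(h)\Bigr]|h|^t\,dh\le C\delta^{1+t}.$$
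Thus $\langle\chi(Gu-u)\rangle\le C\delta^{1+t}$.

Next, cover the support of $1-\chi$ by Lipschitz boundary patches of size comparable to $\delta$, centred on $D$ and with bounded overlap. Each contains a part of $D$ of measure at least $c\delta^{d-1}$. The Poincaré–Friedrichs inequality on these patches, followed by (6), gives
$$\langle(1-\chi)u\rangle\le C\delta\|\nabla U\|_{L^2(\mathcal S_{C\delta})}\le C\delta^{1+t}.$$
This proves (5). Case (E) follows from (1).

In case (I), the operator $T=\mathrm{Id}-\chi G$ is uniformly bounded on $L^2$ by Young's inequality. By (5) with $t=0$, it is uniformly bounded on $H^1_0$ and has norm $O(\delta)$ from $H^1_0$ to $L^2$. Recall that $[L^2,H^1_0]_\tau=\widetilde H^\tau$ [21]. For $\tau=s+\kappa$, interpolation gives
$$\|Tu\|\le C\delta^\tau\|u\|_{\widetilde H^\tau},\qquad \|Tu\|_{\widetilde H^\tau}\le C\|u\|_{\widetilde H^\tau}.$$
Hence $\|Tu\|_{\widetilde H^s}\le C\delta^\kappa\|u\|_{\widetilde H^\tau}$, and (1) finishes the proof. ∎

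## 5. Approximation

**Proposition 9.** For each $r\in(0,r_0]$ there are $C,b>0$ such that, for $u\in\mathcal A_r\cap\operatorname{dom}L$,
$$\inf_{v\in V_p}\|u-v\|_1\le Ce^{-bp}\bigl(\|Lu\|+\|u\|_{\mathcal A_r}\bigr).$$

*Proof.* Normalize the last factor to be $1$. Let $\delta=2^{-k}\le1/(2d+2)$. Extend $Gu$ to the cone over $\Sigma$ by
$$W(\Lambda)=(Gu)\Bigl(\Lambda\Big/\sum_v\Lambda_v\Bigr).$$

Partition $[0,1]$ at $0,\delta,2\delta,4\delta,\dots,1$. Each cell of $\mathcal M_k$ has the form $K\cap Q$, where $Q=\prod_{v\in K}Q_v$ is a product of $d+1$ intervals of this partition. For $\lambda^*\in K\cap Q$ and $\Lambda\in Q$,
$$\tfrac12(\lambda_v^*-\delta)\le\Lambda_v\le2\lambda_v^*+\delta,\qquad |Q_v|\le\Lambda_v+\delta .$$
In particular, $1/4\le\sum_v\Lambda_v\le3$.

Put $\lambda=\Lambda/\sum_v\Lambda_v$. For complex $h$ with $|h_v|\le\epsilon|Q_v|$ and small $\epsilon$, it follows that
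$$\left|\frac{\Lambda_v+h_v}{\sum_w(\Lambda_w+h_w)}-\lambda_v\right|\le C\epsilon(\lambda_v+\delta).$$
By Lemma 7, after scaling $Q$ to the unit cube, $W$ is holomorphic on a fixed Bernstein polyellipse and bounded there by $C\delta^{-d/2}$. Its tensor-product Chebyshev–Lobatto interpolant $\Pi_QW$, of degree $q$ in each variable, therefore satisfies
$$\|W-\Pi_QW\|_{W^{1,\infty}(Q)}\le C\delta^{-d/2-1}e^{-b_1q}.$$

Define $w=\Pi_QW$ on $K\cap Q$. This function is continuous on $\Sigma$. Indeed, suppose $\lambda$ lies in two boxes $Q,Q'\subset\mathbb R^{\mathcal N}$, possibly belonging to different simplices. The smallest faces of $Q$ and $Q'$ containing $\lambda$ coincide. Since interval endpoints are interpolation nodes, both interpolants restrict to the interpolant of $W$ on that face.

Thus $\chi w$ is continuous, vanishes on $D$, and has degree at most $(d+1)q+C_\chi$ on each cell of $\mathcal M_k$. Since $H^1_D$ embeds in $V$, Lemma 8 gives
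$$\|u-\chi w\|_1\le C\delta^\kappa+C\delta^{-d/2-2}e^{-b_1q}.$$
Take $q=\lfloor(p-C_\chi)/(d+1)\rfloor$ and $k=\lfloor cp\rfloor$, with $c\in(0,1)$ sufficiently small. Both terms are then exponentially small in $p$. Moreover $\chi w\in V_p$, because $\mathcal M_p$ refines $\mathcal M_k$. For the finitely many small $p$ excluded by this construction, take $v=0$. ∎

## 6. Proof of Theorem 1 and Corollary 2

Assume $[f]\le1$ and $|F|_\theta\le1$. The spectrum of $L_X$ lies in $[\xi_1,\infty)$. Also,
$$\|v\|_\theta\le\|L_X^{\theta/2}v\|\qquad(v\in X),\tag{7}$$
by interpolation between the equalities at $\theta=0$ and $\theta=1$.

**Step 1: resolvents.** For $z\notin Z'$, put $u=(L-z)^{-1}f$, $u_X=(L_X-z)^{-1}Pf$ and $E(z)=u-u_X$. Let $u^*$ be the Ritz projection of $u$ onto $X$. Propositions 6 and 9 give
$$\|u-u^*\|_1\le C\eta,\qquad\eta=e^{-b_2p},$$
where we may assume $b_2\le1$. Since $L_Xu^*=PLu$,
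$$u^*-u_X=z(L_X-z)^{-1}P(u-u^*).$$
By (2) and (7),
$$\|E(z)\|_\theta\le C\eta(1+|z|)^{\theta/2}.\tag{8}$$
Estimating the two resolvents separately gives $\|E(z)\|_\theta\le C(1+|z|)^{\theta/2-1}$. The geometric mean of the two bounds is
$$\|E(z)\|_\theta\le C\eta^{1/2}(1+|z|)^{(\theta-1)/2}.\tag{9}$$

**Step 2: low frequencies.** For $\mu\ge1$, let $F_\mu(z)=F(z)\mu/(\mu+z)$. Cauchy's formula on $\Gamma=\partial Z'$ and (9) give
$$\|F_\mu(L)f-F_\mu(L_X)Pf\|_\theta\le C\mu\eta^{1/2}\int_\Gamma|z|^{-3/2}|dz|\le C\mu\eta^{1/2}.$$

**Step 3: high frequencies.** For $0<t\le1$, define $f^t=f\min\{1,t^{-1}\min_{v\in K}\lambda_v\}$ on each $K$. Then $f^t\in H^1_0(\Omega)$, $\|f-f^t\|\le Ct^{1/2}$ and $\|f^t\|_1\le Ct^{-1/2}$. With $t=\mu^{-1/2}$, the spectral theorem gives
$$\|(F-F_\mu)(L)f\|_\theta\le\|L(\mu+L)^{-1}f\|\le\|f-f^t\|+\mu^{-1/2}\|f^t\|_1\le C\mu^{-1/4}.$$
For the discrete operator, use the identity
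$$L_X(\mu+L_X)^{-1}Pf=P\bigl(L(\mu+L)^{-1}f+\mu E(-\mu)\bigr).$$
Together with (7) and (8), it gives
$$\|(F-F_\mu)(L_X)Pf\|_\theta\le\|L_X(\mu+L_X)^{-1}Pf\|\le C\mu^{-1/4}+C\mu\eta.\tag{10}$$
Choose $\mu=\eta^{-1/4}$. The total error is at most $C\eta^{1/16}$, which proves the first assertion.

**Step 4: quadrature.** The middle term of (10) decreases in $\mu$, and $2^p\ge\eta^{-1/4}$. We may therefore replace $F(L_X)Pf$ by $F_{2^p}(L_X)Pf$ at cost $C\eta^{1/16}$.

For $\xi\ge\xi_1$, the function $z\mapsto\xi^{\theta/2}F_{2^p}(z)/(z-\xi)$ is holomorphic within distance $c|z'|$ of every $z'\in\Gamma$. Its norm there is at most $C|z|^{-1}\min\{1,2^p/|z|\}$.

Split each ray of $\Gamma$ at arclengths $0,1,2,4,\dots,2^{2p}$. Apply the $p$-point Gauss rule on each piece and discard the tail. Each piece contributes an error at most $Ce^{-b_3p}$, and the tail contributes at most $C2^{-p}$, uniformly in $\xi$. The spectral theorem for $L_X$ and (7) transfer this bound to the operators.

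There are $2p(2p+1)$ nodes. Absorbing the factors $2^p/(2^p+z_j)$ and $1/(2\pi i)$ into the weights completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** For (a), $F(z)=(1+\epsilon^2z)^{-1}$ has $|F|_0\le1$ and $|F|_1\le1/\epsilon$. For (b), take $F(z)=z^{-\beta}$.

For (c), the solution is given in terms of Mittag-Leffler functions by
$$u(t)=E_{\gamma,1}(-t^\gamma L^\beta)f+\int_0^t\tau^{\gamma-1}E_{\gamma,\gamma}(-\tau^\gamma L^\beta)g(t-\tau)\,d\tau,$$
and likewise for $u_X$. For $\nu\in\{1,\gamma\}$ and $|\arg w|\le\pi/4$, one has $|E_{\gamma,\nu}(-w)|\le C/(1+|w|)$; see [17, 1] for both facts.

Hence $F(z)=E_{\gamma,\nu}(-t^\gamma z^\beta)$ has $|F|_0\le C$ and $|F|_\beta\le Ct^{-\gamma/2}$. Theorem 1 and integration in $\tau$ give the two pointwise bounds.

In the space-time bound, the contribution of $g$ follows by integrating its pointwise bound. For the contribution of $f$, take $H=L^2((0,\infty),t^{\gamma-1}dt)$ and $F(z)(t)=E_{\gamma,1}(-t^\gamma z^\beta)$. Then
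$$\|F(z)\|_H^2\le C\int_0^\infty\frac{t^{\gamma-1}\,dt}{(1+t^\gamma|z|^\beta)^2}=\frac C\gamma|z|^{-\beta},$$
so $|F|_\beta\le C$ and Theorem 1 applies. ∎

## 7. Proof of Theorem 3

Put $\ell=\log(1/\varepsilon)$. We show that a cell of degree $p$ can cover volume only $O(((p+1)/\ell)^d)$ in the coordinates $\log x_i$, whereas a volume of order $\ell^d$ must be covered.

**Step 1: a formula for $u$.** For $k\ge1$, the Neumann problem $-w''+k^2w=x(1-x)$ on $(0,1)$ has the solution
$$w=\frac{x(1-x)}{k^2}-\frac2{k^4}+\frac{e^{-kx}+e^{-k(1-x)}}{k^3(1-e^{-k})}.$$
Insert this, with $k^2=1+\mu$, into Balakrishnan's formula
$$L^{-\beta}=\frac{\sin\pi\beta}{\pi}\int_0^\infty\mu^{-\beta}(\mu+L)^{-1}d\mu.$$
We obtain a quadratic polynomial $q_2$ such that
$$u(x)=q_2(x)+\sum_{i=1}^d\int_1^\infty\bigl(e^{-kx_i}+e^{-k(1-x_i)}\bigr)\varphi(k)\,dk,\qquad \varphi(k)=\frac{2\sin\pi\beta}{\pi}\frac{(k^2-1)^{-\beta}}{k^2(1-e^{-k})}.\tag{11}$$
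Here $\varphi(k)\ge ck^{-4}$. Also $\int_1^\infty k\varphi(k)\,dk<\infty$, so $u$ is Lipschitz.

**Step 2: approximation on segments.** Consider any segment in $(0,1)^d$ on which $\tau=x_i$ ranges over $[\tau_0,\tau_1]$, with $R=\log(\tau_1/\tau_0)>0$. Parametrize it by $\tau$, and let $\nu\ge4$ be even.

Every exponential in (11) has nonnegative $\nu$-th derivative along the segment. Keeping only $e^{-kx_i}$ gives
$$\frac{d^\nu u}{d\tau^\nu}\ge c\int_1^\infty k^{\nu-4}e^{-k\tau}dk\ge\frac ce(\nu-4)!\,\tau^{3-\nu}\ge\frac ce\,\nu^{-4}\tau_0^4\,\frac{d^\nu}{d\tau^\nu}\frac1\tau .$$

Let $\mathcal E_{\nu-1}$ denote the error of best uniform approximation on $[\tau_0,\tau_1]$ by polynomials of degree less than $\nu$. We use two classical facts [22]:

* Bernstein's comparison theorem: $|g^{(\nu)}|\le h^{(\nu)}$ implies $\mathcal E_{\nu-1}(g)\le\mathcal E_{\nu-1}(h)$.
* Chebyshev's formula: $\mathcal E_{\nu-1}(1/\tau)=\frac{\tau_1-\tau_0}{2\tau_0\tau_1}\varrho^{\nu-1}$, where $\varrho=\frac{\sqrt{\tau_1}-\sqrt{\tau_0}}{\sqrt{\tau_1}+\sqrt{\tau_0}}=\tanh(R/4)$.

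The prefactor in Chebyshev's formula is at least $\varrho/2$. Also $\varrho\ge e^{-4/R}$, because $\coth y\le1+1/y$. Thus, with $c$ independent of the segment and of $\nu$,
$$\mathcal E_{\nu-1}(u)\ge c\,\nu^{-4}\tau_0^4\,e^{-4\nu/R}.\tag{12}$$

**Step 3: one cell.** We may assume $p_T\le\ell^2$ for all $T$, since otherwise the conclusion is immediate. Set
$$\alpha=\varepsilon^{1/(8(d+2))},\qquad B=[\alpha,\tfrac12]^d,\qquad \operatorname{vol}_{\log}(S)=\int_S\frac{dx}{x_1\cdots x_d}.$$
Fix $T$, and put $T'=\overline T\cap B$ and $\nu=4(p_T+1)$. We claim that
$$\operatorname{vol}_{\log}(T')\le C(\nu/\ell)^d.\tag{13}$$

If $|T'|\le\varepsilon$, then $\operatorname{vol}_{\log}(T')\le\alpha^{-d}\varepsilon\le\varepsilon^{7/8}$, and (13) holds.

Suppose $|T'|>\varepsilon$. Let $q$ be the polynomial $v|_T$. Let $E=\max_{T'}|u-q|$, attained at $x$, and put $E'=\min\{E,1\}$. Markov's inequality on segments from $x$ shows that, on $x+t(T'-x)$ with $0\le t\le1$, the function $u-q$ differs from its value at $x$ by at most $C\nu^2t(1+E)$.

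For $t=cE'/\nu^2$ with small $c$, we get $|u-q|\ge E/2$ on that set. Therefore
$$\varepsilon^2\ge\tfrac14E^2t^d|T'|\ge c(E')^{d+2}\nu^{-2d}\varepsilon .$$
This gives $E'\le C\nu^2\alpha^8$. Since $\nu\le C\ell^2$, the right side is below $1$ for small $\varepsilon$, and then $E=E'$.

For each $i$, apply (12) to a segment in $T'$ joining points where $x_i$ is smallest and largest. We obtain
$$e^{-4\nu/R}\le C\nu^6\alpha^4\le\alpha$$
for small $\varepsilon$. So the range of $\log x_i$ on $T'$ has length $R\le C\nu/\ell$. This proves (13).

**Step 4: summation.** For small $\varepsilon$,
$$c\ell^d\le\operatorname{vol}_{\log}(B)\le C\ell^{-d}\sum_T(p_T+1)^d.$$
Since $\dim\mathbb P_p\ge(p+1)^d/d!$, Theorem 3 follows. ∎

**Consequence.** The exponent is also optimal in Corollary 2(a) and (c), for the same $L$ and $f$ and with $g=0$. Indeed, for positive constants $c_1,c_2$,
$$L^{-1/2}f=c_1\int_0^\infty(1+\epsilon^2L)^{-1}f\,d\epsilon,\qquad L^{-\beta/2}f=c_2\int_0^\infty t^{\gamma/2-1}E_{\gamma,1}(-t^\gamma L^\beta)f\,dt .$$
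The two families of solutions have norms $O(\epsilon^{-2})$ and $O(t^{-\gamma})$. A linear space that approximates either whole family within $\varepsilon$ in $L^2$ therefore approximates the corresponding integral within $C\varepsilon^{1/2}$. Theorem 3 then applies.

## 8. Proof of Theorem 4

Let $\lambda_{(0)}\ge\dots\ge\lambda_{(d)}$ be the $d+1$ largest barycentric coordinates. They are continuous on $\Sigma$ and affine on each simplex of its barycentric subdivision. Put $\delta=2^{-n}$ and cut those simplices along
$$\lambda_{(j)}=2^{-k}\quad(1\le j\le d-1,\ 1\le k\le n),\qquad\text{and}\qquad\lambda_{(d)}=\delta .$$
This gives a cell complex with $O(n^{d-1})$ cells, each with boundedly many faces. Let $\mathcal T_n$ be its barycentric subdivision, with the average of the vertices as the centre of each face.

We may assume $[f]\le1$ and $\delta\le1/(2d+2)$. Put $u=L^{-1}f$ and $\rho=\lambda_{(d-1)}$. The function $\rho$ vanishes exactly on the faces of codimension at least two. The next lemma shows that no geometric grading towards facets is needed.

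**Lemma 10.** There is $r''>0$ such that, for $\lambda\in K$ with $\rho=\rho(\lambda)>0$, the function $U=u\circ\Psi_K$ extends holomorphically to $B_K(\lambda;r'',\rho)$, with bound $C\rho^{-d/2}$.

*Proof.* First let $\lambda$ be interior to $K$, and let $x=\Psi(\lambda)$. Take $r$ small. On a ball of radius $c\lambda_{(d)}$ about $x$, equation (3) with $z=0$ is strongly elliptic with smooth coefficients and data, uniformly for $\zeta\in\mathbb D_r$. Interior estimates show that $u_\zeta$ is continuous and bounded by $C\lambda_{(d)}^{-d/2}$ near $x$.

The value $u_\zeta(x)$ is holomorphic in $\zeta$, being a bounded limit of averages over small balls. For $\zeta_v=h_v/\lambda_v$ with $\sum h_v=0$, we have $\phi_\zeta(\lambda)=\lambda+h$. Hence
$$U\text{ extends holomorphically to }B_K(\lambda;r,0),\text{ with bound }C\lambda_{(d)}^{-d/2}.\tag{14}$$

For general $\lambda$, number the vertices so that $\lambda_0\ge\dots\ge\lambda_d$. Use the last $d$ barycentric coordinates as variables $y_1,\dots,y_d$. Let $\epsilon\in(0,1/2)$ be a constant chosen below. If $\lambda_d\ge\epsilon\rho$, then (14) proves the claim.

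Otherwise, apply (14) at $y^*=(\lambda_1,\dots,\lambda_{d-1},\epsilon\rho)$, whose zeroth coordinate is at least $1/(2d+2)$. On the hyperplane $y_d=\epsilon\rho$, the Cauchy data $U$ and $\rho\,\partial_dU$ are then holomorphic for
$$|y_j-\lambda_j|<r_1\lambda_j\qquad(1\le j<d).$$
They are bounded by $C_\epsilon\rho^{-d/2}$, and $r_1>0$ does not depend on $\epsilon$.

The function $U$ satisfies a linear second-order equation whose coefficients and right side are holomorphic on a fixed complex neighbourhood of $K$. By ellipticity, the coefficient of $\partial_d^2$ is bounded away from zero there, after shrinking the neighbourhood and $r_1$.

Recall that $\lambda_j\ge\rho$ for $j<d$. At each point $(y',\epsilon\rho)$ with $|y_j-\lambda_j|<r_1\lambda_j/2$, rescale the polydisc of radius $r_1\rho/2$ to unit size and apply the Cauchy–Kovalevskaya theorem. For a linear equation, the radius of existence depends only on the coefficient bounds, and the solution is bounded by a constant times the data. We obtain solutions on polydiscs of radius $c\rho$, bounded by $C_\epsilon\rho^{-d/2}$, with $c\in(0,1)$ independent of $\epsilon$.

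By uniqueness, these solutions agree on overlaps and agree with $U$ near $y^*$. By real analyticity they agree with $U$ at all interior points of $K$ that they cover. Choose $\epsilon=c/2$. The region covered then includes
$$|y_j-\lambda_j|<r_1\lambda_j/2\quad(j<d),\qquad |y_d-\lambda_d|<c\rho/2,$$
which contains $B_K(\lambda;r'',\rho)$ for a fixed $r''>0$. ∎

**Step 1: smoothing near the singular faces.** Put $\psi=\min\{1,(2-\rho/\delta)_+\}$ and
$$w=(1-\psi)u+\psi\,\chi Gu .$$
Since $|\nabla\psi|\le C/\delta$, the two estimates of Lemma 8 give $\|u-w\|_{H^1}\le C\delta^\kappa$.

By Lemma 10 and $u\in H^1_D$, the function $u$ is continuous on $\{\rho>0\}$ and vanishes on $D$ there. So $w$ is continuous on $\Sigma$ and vanishes on $D$.

**Step 2: elementwise approximation.** On each $T\in\mathcal T_n$, the functions $\chi$ and $\psi$ are polynomials of bounded degree with values in $[0,1]$. By construction of the mesh,
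$$|\lambda_v'-\lambda_v|\le C(\lambda_v+\rho(\lambda)+\delta)\qquad(\lambda,\lambda'\in T).$$
The term containing $u$ occurs only on elements where $\rho\ge\delta$, and Lemma 10 applies there. The term containing $Gu$ occurs only on elements where $\rho\le2\delta$, and Lemma 7 applies there.

Consequently, the affine pullback of $w|_T$ to the reference simplex is holomorphic on a fixed complex neighbourhood and bounded by $C\delta^{-d/2}$. The Bernstein–Walsh–Siciak theorem [23] and Markov's inequality give polynomials $q_T$ of degree $p$ whose $C^1$ error on the reference simplex is at most $C\delta^{-d/2}e^{-b_4p}$.

**Step 3: continuity.** We use the standard face-by-face correction, for $j=0,\dots,d-1$. Suppose the $q_T$ agree on all faces of dimension less than $j$, vanish on those contained in $D$, and differ from $w$ by at most $\eta$.

For each $j$-face $S$, put $q_S=0$ if $S\subset D$. Otherwise let $q_S$ be the trace of one adjacent $q_T$. For $T\supset S$, the polynomial $q_S-q_T|_S$ is bounded by $2\eta$ and vanishes on $\partial S$. It therefore equals $b_S\,g$, where $g$ is a polynomial and $b_S$ is the product of the barycentric coordinates of $T$ belonging to the vertices of $S$.

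By Markov's inequality, $|g|$ attains at least half its maximum on the concentric copy of $S$ scaled by $1-c/p^2$. On that copy $b_S\ge cp^{-2j-2}$. Thus $|g|\le Cp^{2j+2}\eta$ on $S$.

Add $b_S\,(g\circ\pi_S)$ to $q_T$, where $\pi_S:T\to S$ is an affine retraction. This correction has degree at most $p$, sets the trace on $S$ to $q_S$, and vanishes on every other $j$-face of $T$. Its $C^1$ norm on the reference simplex is at most $Cp^{2j+4}\eta$.

After $d$ stages we have a continuous finite element function $v$ vanishing on $D$. Its $C^1$ error on each reference simplex is at most $Cp^C\delta^{-d/2}e^{-b_4p}$.

**Step 4: scaling.** Each vertex of a cell solves a nonsingular linear system of size $d+1$ with entries in $\{0,\pm1\}$ and right side in $\delta\mathbb Z^{d+1}$. Hence all vertices of $\mathcal T_n$ have coordinates in $(\delta/M_d)\mathbb Z$, for an integer $M_d$ depending only on $d$.

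The affine element maps therefore have determinant at least $c\delta^d$ in absolute value, and their inverses have derivative $O(\delta^{-d})$. Altogether,
$$\|u-v\|_{H^1}\le C2^{-\kappa n}+Cp^C2^{3dn/2}e^{-b_4p}.$$
For $p\ge c_0n$ with $c_0$ large, this is at most $C2^{-\kappa n}$. Céa's lemma proves Theorem 4. ∎

## References

1. J. M. Melenk, A. Rieder, *An exponentially convergent discretization for space-time fractional parabolic equations using hp-FEM*, arXiv:2202.02067.
2. J. M. Melenk, *hp-Finite Element Methods for Singular Perturbations*, Lecture Notes in Math. 1796, Springer, 2002.
3. L. Banjai, J. M. Melenk, C. Schwab, *hp-FEM for reaction-diffusion equations II: Robust exponential convergence for multiple length scales in corner domains*, arXiv:2004.10517.
4. L. Banjai, J. M. Melenk, C. Schwab, *Exponential convergence of hp FEM for spectral fractional diffusion in polygons*, arXiv:2011.05701.
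5. M. Faustmann, C. Marcati, J. M. Melenk, C. Schwab, *Exponential convergence of hp FEM for the integral fractional Laplacian in polygons*, arXiv:2209.11468.
6. M. Faustmann, C. Marcati, J. M. Melenk, C. Schwab, *Weighted analytic regularity for the integral fractional Laplacian in polyhedra*, arXiv:2307.11679.
7. B. Bahr, M. Faustmann, C. Marcati, J. M. Melenk, C. Schwab, *Exponential convergence of hp-FEM for the integral fractional Laplacian on cuboids*, arXiv:2603.09449.
8. I. Babuška, B. Q. Guo, *Approximation properties of the h-p version of the finite element method*, Comput. Methods Appl. Mech. Engrg. 133 (1996).
9. M. Costabel, M. Dauge, S. Nicaise, *Analytic regularity for linear elliptic systems in polygons and polyhedra*, arXiv:1002.1772.
10. D. Schötzau, C. Schwab, T. P. Wihler, *hp-dGFEM for second-order mixed elliptic problems in polyhedra*, Math. Comp. 85 (2016), 1051–1083.
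11. D. Schötzau, C. Schwab, *Exponential convergence of hp-FEM for elliptic problems in polyhedra: mixed boundary conditions and anisotropic polynomial degrees*, Found. Comput. Math. 18 (2018).
12. R. DeVore, K. Scherer, *Variable knot, variable degree spline approximation to $x^\beta$*, in Quantitative Approximation, Academic Press, 1980.
13. W. Gui, I. Babuška, *The h, p and h-p versions of the finite element method in 1 dimension*, I–III, Numer. Math. 49 (1986).
14. J. Aguilar, J. M. Combes, *A class of analytic perturbations for one-body Schrödinger Hamiltonians*, Comm. Math. Phys. 22 (1971).
15. S. Angenent, *Nonlinear analytic semiflows*, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
16. J. E. Castrillón-Candás, F. Nobile, R. Tempone, *Analytic regularity and collocation approximation for elliptic PDEs with random domain deformations*, arXiv:1312.7845.
17. A. Bonito, W. Lei, J. E. Pasciak, *Numerical approximation of space-time fractional parabolic equations*, Comput. Methods Appl. Math. 17 (2017), 679–705.
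18. R. Haller-Dintelmann, H. Meinlschmidt, W. Wollner, *Higher regularity for solutions to elliptic systems in divergence form subject to mixed boundary conditions*, Ann. Mat. Pura Appl. 198 (2019), 1227–1241.
19. J. P. Borthagaray, R. H. Nochetto, *Besov regularity for the Dirichlet integral fractional Laplacian in Lipschitz domains*, J. Funct. Anal. 284 (2023); arXiv:2110.02801.
20. P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.
21. W. McLean, *Strongly Elliptic Systems and Boundary Integral Equations*, Cambridge University Press, 2000.
22. G. Meinardus, *Approximation of Functions: Theory and Numerical Methods*, Springer, 1967.
23. J. Siciak, *On some extremal functions and their applications in the theory of analytic functions of several complex variables*, Trans. Amer. Math. Soc. 105 (1962).
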